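\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{prop*}{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}

\newcommand{\g}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}(n)}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\V}{\mathbb V}
\newcommand{\dD}{\mathbb D}
\newcommand{\ce}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\sB}{\mathsf B}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\Om}{\Omega}
\newcommand{\ot}{\otimes}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}
\title[Tractor formulae in even dimensions]{Tractor Formulae and the Scalar
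Conformal Invariants in Even Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit spanning set for the local scalar conformal invariants
of all weights in every even dimension $n\geq 6$. It consists of complete
contractions of tractor derivatives of the curvature, each of which is
invariant by itself, and of two quadratic invariants of weights $-n$ and
$-n-2$. We prove that these two cannot be omitted. The contractions never
involve the critical derivative of the ambient curvature, so the restriction
on the order in the tractor formulae of \v Cap and Gover disappears. We also
describe all natural tractors which are at least cubic in the curvature, and
we treat dimension four separately.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
By a classical theorem of H.~Weyl, the scalar invariants of a
pseudo--Riemannian metric are spanned by complete contractions of covariant
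derivatives of its curvature. A similar list for conformal structures was one
of the aims of the ambient metric construction of Ch.~Fefferman and
C.R.~Graham, see \cite{FG1}. In odd dimensions this aim has been reached. By
the invariant theory of \cite{BEGr} and the jet isomorphism theorem of
\cite{FG2}, all invariants are obtained from the ambient curvature $\tilde R$
and its covariant derivatives. In even dimensions $n$ the ambient metric is
determined only to finite order, and these sources describe the invariants of
weight $\geq -n$.

Two approaches reach further. C.R.~Graham and K.~Hirachi continued the ambient
metric to all orders, at the cost of choosing an ambiguity tensor. They
announced in \cite{GH} that, apart from finitely many odd invariants of the
type found in \cite{BG}, the conformal invariants are those linear
combinations of complete contractions which do not depend on this choice. This
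characterises the invariants, but one still has to find the combinations.
A.R.~Gover's construction of quasi--Weyl invariants in \cite{Go} uses tractor
calculus and involves no choices. In even dimensions it produces almost all
invariants, but a finite range is left uncovered.

The ambient metric and tractor calculus were related by A.~\v Cap and
A.R.~Gover in \cite{CG}. Their Theorem 3.4 gives tractor formulae for
$\tilde\nabla^\ell\tilde R$ if $\ell<\frac{n-4}2$, and hence for the
invariants built from these tensors. From that order on, their formulae need
the critical derivative $\tilde\nabla^{(n-4)/2}\tilde R$ as an additional
input, and this is not determined by the conformal structure.

We show here that this input is never needed for a scalar conformal invariant.
Let $n\geq6$ be even, and let $\cW$ be the tractor which represents the last
subcritical derivative $\tilde\nabla^{(n-6)/2}\tilde R$. Every scalar
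conformal invariant, whatever its weight, turns out to be a linear combination
of complete contractions of the tractors
$$
X^{\ot j}\ot D^k(\dD^{a_1}\cW\ot\dots\ot\dD^{a_d}\cW),
$$
of similar quadratic expressions involving the obstruction tensor, of finitely
many expressions of Pontryagin type, and of the two invariants
$\tilde\Delta^{n/2-2}\|\tilde R\|^2$ and
$\tilde\Delta^{n/2-1}\|\tilde R\|^2$. Each member of this list is conformally
invariant, so no equations remain to be solved. The precise statement is
Theorem \ref{4.3}. One might hope to do without the last two invariants, but
Theorem \ref{4.4} shows that this is impossible.

In section \ref{2} we reduce the problem to the flat model, where the
invariants of unconstrained tractor fields are easy to describe. The
difficulty is that the curvature satisfies the Bianchi identities. In section
\ref{3} we show that an invariant of degree at least three extends to
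unconstrained fields, up to an obstruction in a Lie algebra homology group.
This group vanishes unless the degree is $n/2$, and then it accounts for the
Pontryagin expressions. This argument is the main new step. It applies to
invariants with values in any tractor bundle, see Theorem \ref{3.4}. Section
\ref{4} deals with quadratic scalar invariants and with dimension four.

The induction on the degree, and the use of $D$ to remove factors $X$, are
taken from \cite{FG2,BEGr,Go}. The Pontryagin expressions are versions of the
exceptional invariants of \cite{BG}. In high degree and in dimension four our
results overlap with those of \cite{Go}. What is new is a list which is
complete in all degrees and weights, and the determination of the exceptions.

\section{Natural tractors and their leading terms}\label{2}
\subsection{Tractor contractions}\label{2.1}
We consider oriented conformal manifolds of any signature and of even
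dimension $n$. Except in \ref{4.5} we assume $n\geq6$. We use the tractor
calculus of \cite{BEGo,Go} as presented in \cite[section 3]{CG}. Thus $h$ is
the tractor metric, $X^A\in\ce^A[1]$ is the canonical tractor, and $\Om$ is
the tractor curvature, a two--form with values in the adjoint tractor bundle.
On tractors of weight $w$ there are conformally invariant operators, given in
ambient terms by
$$
\dD_{AB}=2X_{[A}\tilde\nabla_{B]},\qquad
D_A=(n+2w-2)\tilde\nabla_A-X_A\tilde\Delta .
$$
The first preserves the weight and the second lowers it by one. For $w=1-n/2$
we have $D_A=-X_A\square$, where $\square$ is the conformal Laplacian. If $f$
has weight $w$, then
\begin{equation}\label{XD}
X^AD_Af=w(n+2w-2)f,\qquad D^A(X_Af)=(n+w)(n+2w+2)f .
\end{equation}
Powers $D^k$ and $\dD^a$ denote iterated application with free indices.

For a two--form $\Phi$, possibly tractor valued, put
$\Phi^\natural_{BC}:=\frac3{n-2}D^AX_{[A}\Phi_{BC]}$. This has weight $-2$,
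and one of its components is $(n-4)\Phi$. The tractor $W:=\Om^\natural$
corresponds to $(n-4)\tilde R$, see \cite[3.4, 3.5]{CG}, so it has the
algebraic symmetries of a Weyl tensor. With $m:=n/2-3$ we define
$$
\cW:=D^mW,\qquad
\cO:=D^{A_1}\cdots D^{A_m}\square D_{A_m}\cdots D_{A_1}W .
$$
These have weights $1-n/2$ and $2-n$. By \eqref{XD}, one recovers
$D^j\Phi^\natural$ for $0\leq j\leq m$ from $D^m\Phi^\natural$ by contracting
with $X$. On the flat model, the operator which defines $\cO$ is a nonzero
multiple of the $(n/2-2)$th power of the tractor Laplacian, see \cite{GP1}. Up
to nonlinear terms, $\cO$ is a form of the obstruction tensor, see \cite{GP2}.
Finally, we view the wedge power $\Om^{n/2}$, with all tractor indices free,
as a tractor of weight $-n$.

A \emph{natural tractor} is a weighted tractor field whose components with
respect to a metric are given by universal polynomial expressions in the
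metric, its inverse, its volume form, and the covariant derivatives of its
curvature, and which depends only on the conformal class. A \emph{scalar
conformal invariant} is a natural tractor without indices. By a
\emph{contraction} of a tractor we mean the result of tensoring with copies of
$h$ and of the tractor volume form, permuting indices, and taking traces. It
is \emph{complete} if no index remains. All contractions of
\begin{equation}\label{form}
X^{\ot j}\ot D^k(\dD^{a_1}U_1\ot\dots\ot\dD^{a_d}U_d),
\qquad U_i\in\{\cW,\cO\},
\end{equation}
and of $D^k\Om^{n/2}$ are natural tractors. We will work with complex
coefficients, since one can take real parts at the end.

\subsection{Modules}\label{2.2}
Let $\g=\g_{-1}\oplus\g_0\oplus\g_1$ be the complexified conformal algebra of
flat space, and let $\V=\C^{n+2}$ be its standard representation. The
translations $p_1,\dots,p_n$ span $\g_{-1}$. We put $R:=\C[p_1,\dots,p_n]$ and
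$q:=p^ap_a$. By a \emph{module} we mean a $\g$--module which is graded by the
dilation in $\g_0$, with finite dimensional homogeneous parts and with degrees
bounded below. The $p_a$ raise the degree by one. The letters $\F$ and $\G$
denote finite dimensional tensor modules, and we identify these with their
duals.

Let $\sM(w)$ be the module of linear functionals on the jets at the origin of
sections of $\ce[-w]$. This generalised Verma module is free over $R$ on one
generator of degree $w$. It is well known that $\sM(w)$ is simple for
$w\geq n/2$, and that
$$
\sS:=\sM(n/2-1)
$$
has the simple submodule $q\sS\cong\sM(n/2+1)$ with simple quotient $R/qR$,
see \cite{EG,BC}. Tractor bundles are trivial on the flat model, so
$\sM(w)\ot\F$ plays the same role for $\F$--valued tractors of weight $-w$.

We write $\Inv(\sY)$ for the space of vectors in $\sY$ which are killed by
$\g_1$ and by $\so\subset\g_0$. If each $\sY_i$ is a module of functionals on
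jets, then an element of degree $w$ in $\Inv(\sY_1\ot\dots\ot\sY_d\ot\F)$ is
the same as an invariant $d$--linear differential operator on the flat model,
with values in $\F$--valued tractors of weight $-w$.

Let $\sY^\vee$ be the graded dual of $\sY$, twisted by the Chevalley
anti--involution, which exchanges $\g_{-1}$ and $\g_1$. This duality is exact,
commutes with tensor products, and fixes simple modules up to isomorphism,
see \cite[3.2, 3.3]{Hu}. We abbreviate
$$
H_i(\sY):=H_i(\g_{-1},\sY)=\Tor^R_i(\sY,\C).
$$
This is Koszul homology. It vanishes for $i>n$, and $H_n(\sY)$ consists of the
vectors killed by all $p_a$. Moreover
$H_i(\sY\ot\sY')\cong\Tor_i^R(\sY,\sY')$, and $H^i(\g_1,\sY)$ is the graded
dual of $H_i(\sY^\vee)$. So for a surjection $\sY\to\sY'$ with kernel $\sN$,
the long exact cohomology sequence gives
\begin{equation}\label{coker}
\dim\operatorname{coker}\big(\Inv(\sY)\to\Inv(\sY')\big)
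\leq\dim H_1(\sN^\vee)^{\so}.
\end{equation}

\subsection{Leading terms}\label{2.3}
Evaluate a nonzero natural tractor $I$ on the metrics $g_0+t\psi$, with $g_0$
flat, and expand in $t$. The lowest power $t^d$ which occurs for some $\psi$
defines the \emph{principal degree} $d$, and its coefficient is the
\emph{leading term} of $I$. Using normal coordinates one sees that $2d$ is
bounded by the number of indices of $I$ minus its weight. Hence, to express
$I$ by a given family of natural tractors, it suffices to match leading terms
repeatedly.

By naturality, the leading term is equivariant under conformal Killing fields,
and it is unchanged by adding $\mathcal L_\xi g_0+fg_0$ to $\psi$. Let $\sW$
be the module of those functionals on jets of $\psi$ which vanish on all
$\mathcal L_\xi g_0+fg_0$. By polarisation, the leading term of an
$\F$--valued natural tractor is then an element of $\Inv(\sW^{\ot d}\ot\F)$.
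The conformal deformation complex is exact on jets, see \cite{GG,Gr}, so $\sW$
is generated over $R$ by the linearised Weyl tensor $C_{abcd}$, which has
degree two.

We will compare $\sW$ with the module $\sZ$ of functionals on jets of closed
two--forms. This is generated by elements $\Phi_{ab}$ of degree two, and the
Poincar\'e lemma gives an exact sequence
\begin{equation}\label{koszul}
0\to\sZ\to R\ot\C^n\to R\to\C\to0 .
\end{equation}
The linearisation of $\Om$ is a closed $\g$--valued two--form, so it defines a
homomorphism $\omega:\sZ\ot\g\to\sW$. The composition series in the following
lemma are known, see \cite{BC} and \cite[section 1]{Gr}.

\begin{lem*}
(1) There is an exact sequence $0\to\sT\to\sZ\to\sL\to0$ with $\sT$ and $\sL$
simple. Here $\sT\cong(R\ot\C^n)/Rp$, and $q$ is nilpotent on $\sL$.

\noindent
(2) The map $\omega$ is a split surjection. There is an exact sequence
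$0\to\sT'\to\sW\to\sL'\to0$ with $\sT'$ and $\sL'$ simple, where $\sT'$ is
generated by the linearised obstruction tensor $q^{n/2-2}p^ap^cC_{abcd}$, of
degree $n$.

\noindent
(3) For $w\geq n/2$, every homomorphism $\sM(w)\ot\F\to\sW$ has values in
$\sT'$.
\end{lem*}
\begin{proof}
(1) The functional $J_b:=q^{n/2-2}p^a\Phi_{ab}$ is conformally invariant, see
\cite{BrG}, and $p^bJ_b=0$. It generates a submodule $\sT$ which is a quotient
of $(R\ot\C^n)/Rp$. Since $q^{n/2-1}\Phi_{ab}=p_aJ_b-p_bJ_a$, the element $q$
is nilpotent on $\sL:=\sZ/\sT$.

These modules have trivial infinitesimal character. So the lowest part of any
simple subquotient is a summand of $\Lambda^i\C^n$ in degree $i$, for some
$i$. Now $(R\ot\C^n)/Rp$ starts in degree $n-1$ and has no scalars in degree
$n$, so it is simple and equals $\sT$. Only the $\so$--highest weights
$(\ell,0,\dots)$ and $(\ell,1,0,\dots)$ occur in $R\ot\C^n$, so a proper
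nonzero submodule of $\sL$ would start with $\Lambda^i\C^n$ for some
$i\geq n-2$. But $\sZ$ contains no scalars, its only vector in degree $n-1$ is
$J$, and its only two--form in degree $n-2$ is $q^{n/2-2}\Phi_{ab}$. For
distinct $a,b,c$, the $c$th generator of $\g_1$ maps the latter to a nonzero
multiple of $q^{n/2-3}p_c\Phi_{ab}$, which is nonzero in $\sL$. Thus $\sL$ is
simple.

(2) Tensoring with $\g$ and projecting to the infinitesimal character of $\g$
is an equivalence of categories, see \cite[7.8]{Hu}. It takes the dual of the
de~Rham complex to the dual of the deformation complex, compare \cite{CS}.
Hence it takes $\sZ$ to a direct summand of $\sZ\ot\g$ isomorphic to $\sW$,
and it takes $\sT$ and $\sL$ to simple modules $\sT'$ and $\sL'$. The map
$\omega$ kills the other infinitesimal characters. It is onto, because the
Weyl tensor is a component of $\Om$. So it is an isomorphism on that summand.
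The linearised obstruction tensor, see \cite{FG2,GP2}, generates a nonzero
submodule which vanishes in degree two, and this has to be $\sT'$.

(3) By (1), $q$ is nilpotent on $\sL'\ot\F\subset\sL\ot\g\ot\F$. It is
injective on the simple module $\sM(w)$, so every homomorphism
$\sM(w)\to\sL'\ot\F$ vanishes.
\end{proof}

\subsection{Invariants of unconstrained tractors}\label{2.4}
For arguments which are not subject to any differential equation, the
invariant theory is elementary.

\begin{prop*}
On the flat model, let $I$ be an invariant $d$--linear differential operator
which maps tractors $u_i$ of integer weights $-w_i$ to tractors of integer
weight $-w$. Put $s:=w_1+\dots+w_d$.

\noindent
(1) If $w\leq s$, then $I$ is a linear combination of contractions of the
tractors $X^{\ot(s-w)}\ot\dD^{a_1}u_1\ot\dots\ot\dD^{a_d}u_d$.

\noindent
(2) If $w>s\geq n$, then $I$ is a linear combination of contractions of the
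tractors $D^{w-s}(\dD^{a_1}u_1\ot\dots\ot\dD^{a_d}u_d)$.
\end{prop*}
\begin{proof}
Since the tractor bundles are trivial, we may move all tractor indices to the
target. So let the $u_i$ be densities and let $I$ be $\F$--valued.

(1) Let $r$ be the total order of $I$. Identify the cotangent space at the
origin with $\g_1$, and the fibre of $\ce[-1]$ with $\C X\subset\V$. Then the
symbol of $I$ is a $(\g_0\oplus\g_1)$--equivariant map to $\F$ from
$$
E:=S^{s-w}(\C X)\ot S^r(\g_1^{\oplus d})\ \subset\
\mathbb U:=S^{s-w}\V\ot S^r(\g^{\oplus d}).
$$
As $\g_1$ kills $E$, the symbol has values in $\F^{\g_1}$. It extends to a
$\g_0$--homomorphism $\mathbb U^{\g_1}\to\F^{\g_1}$ by complete reducibility.
By highest weight theory this is the restriction of a $\g$--homomorphism
$\mathbb U\to\F$, which by Weyl's theorem is a linear combination of
contractions. The symbol of $\dD$ is the inclusion $\g_1\to\g$. So we obtain
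an operator of the claimed form with the same symbol as $I$, and (1) follows
by induction on $r$.

(2) Part (1) applies to $X^{\ot(w-s)}\ot I$, which has weight $-s$. We remove
the factors $X$ one at a time by the second formula in \eqref{XD}. This is
only applied to tractors $f$ of weight less than $-n$, so none of the
constants vanishes.
\end{proof}

\section{Invariants of degree at least three}\label{3}
The operator $\Phi\mapsto D^m\Phi^\natural$ defines a homomorphism
$\sB\to\sZ$, where $\sB:=\sS\ot\V^{\ot(m+2)}$. It is surjective, since $\Phi$
can be recovered from $D^m\Phi^\natural$. We denote its kernel by $\sN$. To
apply Proposition \ref{2.4} we have to lift invariants from $\sZ^{\ot d}$ to
$\sB^{\ot d}$, and by \eqref{coker} this is a question about Koszul homology.

\subsection{}\label{3.1}
We begin with three facts on tensor products.

\begin{lem*}
Let $\sY$ be a module.

\noindent
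(1) We have $H_i(\sY\ot\sS^\vee)=0$ for $i\geq2$. This also holds for $i=1$ if
$q$ is injective on $\sY$.

\noindent
(2) We have $H_i(\sY\ot\sZ^\vee)\cong H_{i+2}(\sY)$ as $\so$--modules for
$i\geq3$. This also holds for $i=1$ if $q$ is injective on $\sY$ and
$H_{n-1}(\sY)=0$.

\noindent
(3) If $H_n(\sY_1)=H_n(\sY_2)=0$, then $q$ is injective on
$\sY_1\ot\sY_2\ot\sY$.
\end{lem*}
\begin{proof}
(1) Both composition factors of $\sS$ are self--dual, so there is an exact
sequence of $R$--modules $0\to R/qR\to\sS^\vee\to R\to0$. Now
$\Tor_i(\sY,R/qR)$ vanishes for $i\geq2$, and for $i=1$ it is the kernel of
$q$ on $\sY$.

(2) By Lemma \ref{2.3} and self--duality of simple modules we have exact
sequences
$$
0\to\sL\to\sZ^\vee\to\sT\to0,\qquad 0\to\sT\to\sZ\to\sL\to0 .
$$
The resolution $0\to R\to R\ot\C^n\to\sT\to0$ shows that $\Tor_i(\sY,\sT)=0$
for $i\geq2$. Together with \eqref{koszul}, this gives for $i\geq3$
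\begin{equation}\label{chain}
\Tor_i(\sY,\sZ^\vee)\cong\Tor_i(\sY,\sL)\cong\Tor_i(\sY,\sZ)\cong
H_{i+2}(\sY).
\end{equation}
The last isomorphism holds for $i=1$ as well. Under the additional hypotheses
we have $\Tor_1(\sY,\sT)=H_n(\sY)=0$. So \eqref{chain} holds for $i=1$ once we
know that the connecting map $\Tor_1(\sY,\sL)\to\sY\ot_R\sT$ vanishes. Its
source is killed by a power of $q$, so it suffices to show that $q$ is
injective on $\sY\ot_R\sT=(\sY\ot\C^n)/p\sY$. Suppose that $qv_a=p_ay$ for
all $a$. Then $q(p_av_b-p_bv_a)=0$ and hence $p_av_b=p_bv_a$. As
$H_{n-1}(\sY)=0$, this implies $v_a=p_ay'$ for some $y'\in\sY$, as required.

(3) The associated primes of $\sY_1$ and $\sY_2$ are homogeneous and
$SO(n,\C)$--stable, and by assumption the maximal ideal is not among them. So
the corresponding varieties are $\C^n$ or the null cone. The associated primes
of $\sY_1\ot\sY_2$ over $R\ot R$ correspond to products of two such varieties.
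The element $q$ acts as the polynomial $(p^{(1)}+p^{(2)})^2$, which does not
vanish identically on any of these products. Thus $q$ is injective on
$\sY_1\ot\sY_2$. For the threefold product, consider the component of an
element which has lowest degree in the factor $\sY$.
\end{proof}

\subsection{Extension to unconstrained tractors}\label{3.2}
We can now bound the obstruction to lifting.

\begin{prop*}
For $d\geq3$ and any $\G$, the image of $\Inv(\sB^{\ot d}\ot\G)$ in
$\Inv(\sZ^{\ot d}\ot\G)$ has codimension at most $\dim H_{2d}(\G)^{\so}$. In
particular, it is the whole space unless $2d=n$.
\end{prop*}
\begin{proof}
By parts (1) and (2) of Lemma \ref{3.1}, $H_n(\sB^\vee)=0$, and $H_{n-1}$ and
$H_n$ vanish on any tensor product with a factor $\sZ^\vee$. The exact
sequence
\begin{equation}\label{BN}
0\to\sZ^\vee\to\sB^\vee\to\sN^\vee\to0
\end{equation}
then gives $H_n(\sN^\vee)=0$. By part (3), $q$ is therefore injective on any
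tensor product with at least two factors taken from $\sZ^\vee$, $\sB^\vee$ and
$\sN^\vee$.

We replace the factors $\sZ$ by $\sB$ one at a time and use \eqref{coker}. In
the first step the relevant homology is that of $\sY\ot\sZ^\vee$, where
$\sY=\sN^\vee\ot(\sZ^\vee)^{\ot(d-2)}\ot\G$. Since $d\geq3$, we know that $q$
is injective on $\sY$ and that $H_{n-1}(\sY)=0$. Applying Lemma \ref{3.1}(2)
first with $i=1$ and then with $i=3,5,\dots$, we get
$$
H_1(\sY\ot\sZ^\vee)\cong H_3(\sY)\cong\dots\cong H_{2d-1}(\sN^\vee\ot\G).
$$
Since $H_i(\sB^\vee\ot\G)=0$ for $i\geq2$, the sequence \eqref{BN} identifies
this with $H_{2d-2}(\sZ^\vee\ot\G)\cong H_{2d}(\G)$.

In each later step the relevant homology is
$$
H_1\big((\sB^\vee)^{\ot a}\ot\sN^\vee\ot(\sZ^\vee)^{\ot(d-a-1)}\ot\G\big),
\qquad 1\leq a\leq d-1 .
$$
After splitting off one factor $\sS^\vee$, there remain $d-1\geq2$ factors
from the above list. So this group vanishes by Lemma \ref{3.1}(1), and the
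bound follows.

Finally, Kostant's theorem \cite{Ko} describes $H_i(\G)$. For $0<i<n$ the
$\so$--highest weight of each of its components has first entry at least one.
Hence $H_{2d}(\G)^{\so}=0$ unless $2d=n$.
\end{proof}

\subsection{The degree $n/2$}\label{3.3}
In the remaining degree the obstruction is really present, and it is accounted
for by the wedge product.

\begin{prop*}
If $2d=n$, then $\Inv(\sZ^{\ot d}\ot\G)$ is spanned by the image of
$\Inv(\sB^{\ot d}\ot\G)$ and the operators
\begin{equation}\label{wedge}
(\Phi_1,\dots,\Phi_d)\mapsto
\varphi\big(D^k(\Phi_1\wedge\dots\wedge\Phi_d)\big),
\end{equation}
where $k\geq0$ and $\varphi:S^k_0\V\to\G$ is a $\g$--homomorphism.
\end{prop*}
\begin{proof}
Let $K_a$ be the standard basis of $\g_1$ and $\kappa^a$ the dual basis. As
vector fields, the $K_a$ act on the coordinates by
$K_ax_b=2x_ax_b-|x|^2\delta_{ab}$, which is symmetric in $a$ and $b$. Hence
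$\sum\kappa^a\ot dx_a$ is a one--cocycle of $\g_1$. Its square
$$
c:=\sum\kappa^a\wedge\kappa^b\ot dx_a\wedge dx_b
$$
is a two--cocycle with values in the closed polynomial two--forms. An operator
$I\in\Inv(\sZ^{\ot d}\ot\G)$, followed by evaluation at the origin, is a
$\g_1$--equivariant map to $\G$. So the cup product defines a class
$$
\gamma(I):=[I(c,\dots,c)(0)]\in H^n(\g_1,\G)^{\so}.
$$
The class of $D^mc^\natural$ lies in the second cohomology of $\g_1$ with
values in the graded dual of $\sB$. This group is isomorphic to
$H_{n-2}(\sB^\vee)=0$. Thus $\gamma$ vanishes on the image of
$\Inv(\sB^{\ot d}\ot\G)$.

On the other hand, $H^n(\g_1,\G)=\Lambda^n\g_1^*\ot\G/\g_1\G$. Its
$\so$--invariant part is spanned by the classes of the elements
$\varphi(Y^k)$, where $Y\in\V$ is the null vector dual to $X$ in the flat
scale. The operator $D^k$ maps the constant density of weight $-n$ to a
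nonzero multiple of $Y^k$. So $\gamma$ maps the span of the operators
\eqref{wedge} onto $H^n(\g_1,\G)^{\so}$. The dimension of this space is the
bound in Proposition \ref{3.2}, and the result follows.
\end{proof}

\subsection{}\label{3.4}
Putting these results together, we obtain the following.

\begin{thm*}
Let $n\geq6$ be even. Every natural tractor of principal degree at least
three, of any rank and weight, is a linear combination of contractions of the
tractors
$$
X^{\ot j}\ot D^k(\dD^{a_1}\cW\ot\dots\ot\dD^{a_d}\cW),
\qquad d\geq3,\quad jk=0,
$$
and of contractions of the tractors $D_{(A_1}\cdots D_{A_k)_0}\Om^{n/2}$.
\end{thm*}
\begin{proof}
The leading term lies in $\Inv(\sW^{\ot d}\ot\F)$ for some $d\geq3$. Since
$\omega$ splits, it lifts to $\Inv(\sZ^{\ot d}\ot\G)$ with
$\G=\g^{\ot d}\ot\F$. By Propositions \ref{3.2} and \ref{3.3}, the lift is the
sum of operators \eqref{wedge} and of the image of an element of
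$\Inv(\sB^{\ot d}\ot\G)$. The former give leading terms of contractions of the
second kind. The latter is an invariant operator on $d$ unconstrained tractors
of weight $1-n/2$, into which one inserts the linearisation of $\cW$. Since
$d(n/2-1)\geq n$, Proposition \ref{2.4} applies to it in every weight, and it
gives leading terms of contractions of the first kind. Subtracting these
contractions raises the principal degree, and by \ref{2.3} the process
terminates.
\end{proof}

\section{Scalar invariants}\label{4}
\subsection{}\label{4.1}
The proof of Proposition \ref{3.2} needs three factors, so quadratic
invariants require another argument. We first collect two tools.

Consider a vector of degree $\delta$ which is killed by $\g_1$ and has
$\so$--type $\lambda$. The Casimir element acts on it by
$$
\beta(\delta,\lambda):=\delta(\delta-n)+
\textstyle\sum_i\lambda_i(\lambda_i+n-2i).
$$
We write $\ell$ for $\lambda=(\ell,0,\dots,0)$. If $j=w-\delta>0$ and
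$\delta\geq n$, then $\beta(w,0)-\beta(\delta,0)\geq j(j+n)$. Hence
\begin{equation}\label{cas}
\beta(\delta,\ell)<\beta(w,0)\qquad\text{for $n\leq\delta<w$ and
$0\leq\ell\leq w-\delta$.}
\end{equation}

\begin{lem*}
If $\sY$ vanishes in degrees less than $n$, then any surjection $\sY\to\sY'$
maps $\Inv(\sY)$ onto $\Inv(\sY')$.
\end{lem*}
\begin{proof}
An element of degree $w$ in $\Inv(\sY')$ has an $\so$--invariant preimage $y$
of degree $w$ in the generalised eigenspace of the Casimir element for
$\beta(w,0)$. Let $j$ be maximal such that $S^j\g_1\cdot y\neq0$. This space
is killed by $\g_1$, has degree $w-j\geq n$, and consists of types
$\ell\leq j$. By \eqref{cas} we must have $j=0$.
\end{proof}

Next, write the ambient metric in the normal form
$2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho$ of \cite{FG2}. Here $g_\rho$ is
determined up to $\rho^{n/2}A+O(\rho^{n/2+1})$ with $A$ trace--free. By
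\cite[Chapter 6]{FG2}, the components of $\tilde R$ involving $\partial_t$
vanish. Writing $\infty$ for the $\rho$--direction, the others are given at
$t=1$ by
\begin{align*}
\tilde R_{abcd}&=R_{abcd}+\tfrac12(g_{ad}g'_{bc}+g_{bc}g'_{ad}
 -g_{ac}g'_{bd}-g_{bd}g'_{ac})+\tfrac\rho2(g'_{ac}g'_{bd}-g'_{ad}g'_{bc}),\\
\tilde R_{\infty bcd}&=\tfrac12(\nabla_dg'_{bc}-\nabla_cg'_{bd}),\qquad
\tilde R_{\infty bc\infty}=\tfrac12g''_{bc}-\tfrac14g^{ef}g'_{be}g'_{cf}.
\end{align*}
All quantities on the right refer to $g_\rho$. It follows that
\begin{equation}\label{norm}
\|\tilde R\|^2|_{t=1}=|\tilde R_{abcd}|^2-8\rho|\tilde R_{\infty bcd}|^2
+16\rho^2|\tilde R_{\infty bc\infty}|^2 .
\end{equation}
The ambiguity changes $\tilde R_{abcd}$ at order $\rho^{n/2-1}$ only by a
trace term, and $\tilde R_{abcd}$ is trace--free at $\rho=0$. So
$\|\tilde R\|^2$ is determined modulo $\rho^{n/2}$, and
$$
Q_j:=\tilde\Delta^j\|\tilde R\|^2\big|_{\rho=0},\qquad 0\leq j\leq n/2-1,
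$$
is a conformal invariant of weight $-4-2j$.

\subsection{Quadratic invariants}\label{4.2}
Of the $Q_j$, only the last two have to be added to our list.

\begin{prop*}
The leading term of a scalar conformal invariant of principal degree two is
the leading term of a linear combination of $Q_{n/2-2}$, $Q_{n/2-1}$, and
complete contractions of \eqref{form} with $d=2$ and $U_2=\cW$.
\end{prop*}
\begin{proof}
Let $I\in\Inv(\sW\ot\sW)$ be the leading term. We first study its image in
$\Inv(\sL'\ot\sL')$. As $\sL'$ is self--dual, this space is dual to
$(\sL'\ot_R\sL')^{\so}$, which is spanned by complete contractions of
$C\ot C\ot p\ot\dots\ot p$. The volume form does not contribute, since
alternating more than five of these indices gives zero. Put
$C^{(1)}_{bcd}:=p^aC_{abcd}$ and $C^{(2)}_{bd}:=p^cC^{(1)}_{bcd}$. Then every
complete contraction is a multiple of a power of $q$ times one of
$C\cdot C$, $C^{(1)}\cdot C^{(1)}$ and $C^{(2)}\cdot C^{(2)}$. The Bianchi
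identities give
$$
(n-3)q\,C\cdot C=2(n-2)C^{(1)}\cdot C^{(1)},\qquad
q\,C^{(1)}\cdot C^{(1)}=2C^{(2)}\cdot C^{(2)},
$$
and $q^{n/2-2}C^{(2)}=0$ in $\sL'$. So $(\sL'\ot_R\sL')^{\so}$ is spanned by
the $q^jC\cdot C$ with $0\leq j\leq n/2-1$. Thus $\Inv(\sL'\ot\sL')$ has
dimension at most one in the degrees $4+2j$ for these $j$, and it vanishes in
all other degrees.

We claim that it is spanned by the images of the $Q_j$. Take
$\psi_i=e^{\xi_i\cdot x}\sigma_i$ for $i=1,2$, with $\xi_i$ null and
$\sigma_i$ trace--free and orthogonal to $\xi_i$. These solve the linearised
Einstein equation. So $\sT'$ vanishes on them, and we may take the linearised
$g_\rho$ to be independent of $\rho$. The bilinear form associated to the
quadratic part of $Q_j$ then has the value
$(2\xi_1\cdot\xi_2)^jC(\psi_1)\cdot C(\psi_2)$, which is generically nonzero.
This proves the claim. For these $\psi_i$ the linearised ambient curvature is
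harmonic. So for $j\leq m$ the invariant $D^jW\cdot D^jW$ has a nonzero
multiple of the same value, and we may use it in place of $Q_j$. It is a
multiple of a complete contraction of $X^{\ot2(m-j)}\ot\cW\ot\cW$.

After subtracting one of these invariants, $I$ lies in
$\sT'\ot\sW+\sW\ot\sT'$. By Lemma \ref{4.1} it is a sum of elements of
$\Inv(\sT'\ot\sW)$ and $\Inv(\sW\ot\sT')$. Since we finally insert the same
$\psi$ twice, we may assume $I\in\Inv(\sT'\ot\sW)$.

Let $\F$ be the module of tensors over $\V$ with Weyl symmetries. The
linearisation of $\cO$ defines a homomorphism $\sM(n-2)\ot\F\to\sW$. It is
nonzero, as one sees on plane waves with non--null covector. So by Lemma
\ref{2.3} its image is $\sT'$. The Casimir element acts on $\sW$ by $2n$, so
the generalised eigenspace $\sY\subset\sM(n-2)\ot\F$ for $2n$ still maps onto
$\sT'$. Now $\sM(n-2)\ot\F$ is filtered by generalised Verma modules, one for
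each $\g_0$--component of $\F$. Those which start in a degree less than $n-2$
have the Casimir eigenvalues
$$
\beta(n-4,2)=16-2n,\quad \beta(n-3,(2,1))=6,\quad \beta(n-3,1)=8-2n,
$$
and none of these equals $2n$. Hence $\sY\ot\sW$ vanishes in degrees less than
$n$, and Lemma \ref{4.1} lifts $I$ to $\Inv(\sM(n-2)\ot\F\ot\sW)$.

The module $\sM(n-2)$ is simple, so $\sM(n-2)^\vee$ is free over $R$. By
\eqref{coker}, we can therefore also lift the second factor from $\sW$ to
$\sB\ot\g$. Thus $I$ is obtained by inserting the linearisations of $\cO$ and
$\cW$ into an invariant operator on unconstrained tractors. Since
$(n-2)+(n/2-1)\geq n$, Proposition \ref{2.4} completes the proof.
\end{proof}

\subsection{The complete list}\label{4.3}
We can now prove the main result.

\begin{thm*}
Let $n\geq6$ be even. The scalar conformal invariants in dimension $n$, of all
weights, are spanned by the constants and the following invariants:

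\noindent
(1) The complete contractions of
$$
X^{\ot j}\ot D^k(\dD^{a_1}\cW\ot\dots\ot\dD^{a_d}\cW)\quad(d\geq2)
\qquad\text{and}\qquad
X^{\ot j}\ot D^k(\dD^{a_1}\cO\ot\dD^{a_2}\cW).
$$

\noindent
(2) The complete contractions of $D_{(A_1}\cdots D_{A_k)_0}\Om^{n/2}$. These
vanish unless $n$ is divisible by four and $k\leq n/2$.

\noindent
(3) The two invariants $Q_{n/2-2}$ and $Q_{n/2-1}$.

\noindent
For invariants which do not depend on the orientation, one needs neither (2)
nor the tractor volume form.
\end{thm*}
\begin{proof}
There are no scalar invariants of principal degree one, since every complete
contraction of $C\ot p\ot\dots\ot p$ vanishes. By Proposition \ref{4.2}, we
can raise the principal degree of a non--constant invariant to at least three
by subtracting invariants from (1) and (3). Then Theorem \ref{3.4} applies.

In (2) at most $n+1$ indices can be alternated, so the tractor volume form
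does not occur. A complete contraction therefore splits into closed chains of
factors $\Om$ and open chains which end in two symmetrised indices. Each chain
must have positive even length, which gives the conditions on $n$ and $k$. The
last statement follows by taking the even part under change of orientation.
\end{proof}

\subsection{The two exceptions}\label{4.4}
It remains to show that (3) cannot be dropped.

\begin{thm*}
Let $n\geq6$ be even and $j\in\{n/2-2,\,n/2-1\}$. The quadratic part of $Q_j$
cannot be obtained by inserting the linearisation of $\cW$ into both arguments
of an invariant bilinear operator on tractor bundles. Moreover, $Q_j$ is not a
linear combination of invariants of types (1) and (2) in Theorem \ref{4.3}.
\end{thm*}
\begin{proof}
The weight of $Q_j$ is $-n-k$ with $k\in\{0,2\}$. The lowest part of
$\sT'\ot\sW$ has degree $n+2$, and it is the product of the trace--free
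symmetric two--tensors with the Weyl tensors. Hence
\begin{equation}\label{none}
(\sT'\ot\sW)^{\so}=0\quad\text{in degrees $\leq n+2$.}
\end{equation}
So contractions involving $\cO$ have no quadratic part in these weights, and
the second statement follows from the first.

Let $I$ be an invariant bilinear operator on $\F$--valued tractors of weight
$1-n/2$, with values in $\ce[-n-k]$. View $\tau\in S^k_0\V$ as a density of
weight $k$. Integration by parts gives
$$
\tau I(u_1,u_2)=\langle u_1,P_\tau u_2\rangle+\text{divergence},
$$
with a unique differential operator $P_\tau$. By uniqueness,
$u\mapsto(\tau\mapsto P_\tau u)$ is an invariant operator with values in
tractors of weight $-1-n/2$. If we insert the linearisation of $\cW$, then by
Lemma \ref{2.3}(3) all components of the result lie in $\sT'$. Now take
$\tau=1$ in the flat scale. Then
$\langle\cW(\psi_1),P_1\cW(\psi_2)\rangle$ is an $\so$--invariant element of
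degree $n+k$ in $\sW\ot\sT'$, so it vanishes by \eqref{none}. Thus
$I(\cW(\psi_1),\cW(\psi_2))$ is the divergence of a bilinear expression with
constant coefficients. In particular, it vanishes on any pair
$\psi_\pm=e^{\pm\xi\cdot x}\sigma$.

We show that this fails for $Q_j$. Choose $|\xi|^2=2$, and choose $\sigma$
trace--free and orthogonal to $\xi$ with $|\sigma|^2=1$. Put $a:=1-n/2$. The
linearised $g_\rho$ is $\phi(\rho)\psi_\pm$, and the linearised ambient
equation is $\rho\phi''+a\phi'=\phi$. So $\phi$ has the Taylor coefficients
$\phi_i=1/(i!\,(a)_i)$ for $i<n/2$, where $(a)_i=a(a+1)\cdots(a+i-1)$. By
\eqref{norm}, the value of the bilinear part of $\|\tilde R\|^2$ on
$(\psi_+,\psi_-)$ is $t^{-4}f(\rho)$ with
$$
f=4\phi^2+4\phi\phi'+(8\rho-2a)\phi'^2+4\rho^2\phi''^2 .
$$
The Taylor coefficient $f_j$ does not involve $\phi_{j+1}$, since
$\phi_0=a\phi_1$. So we may compute it for generic $a$, where
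$\phi={}_0F_1(a;\rho)$, $\phi'=a^{-1}{}_0F_1(a+1;\rho)$, and
$$
f=8\phi^2+4(1-2a)\phi\phi'+\big(8\rho-2a(1-2a)\big)\phi'^2 .
$$
By Vandermonde's identity, the coefficient of $\rho^j$ in
${}_0F_1(a;\rho)\,{}_0F_1(b;\rho)$ is $(a+b+j-1)_j/(j!\,(a)_j(b)_j)$.
Collecting terms gives
$$
f_j=\frac{4\,(2a+j+1)_{j-1}\,(2a+2j+1)}{j!\,(a)_j^2}.
$$
For $2a=2-n$ and $1\leq j\leq n/2-1$, all factors of $(2a+j+1)_{j-1}$ and of
$(a)_j$ are negative, and $2a+2j+1$ is odd. Hence $f_j\neq0$. The flat ambient
Laplacian maps $t^w\rho^i$ to $i(n+2w-2i)t^{w-2}\rho^{i-1}$. So the value of
$Q_j$ on $(\psi_+,\psi_-)$ is
$$
j!\,f_j\prod_{i=0}^{j-1}(n-8-2j-2i),
$$
and this is nonzero for $j\geq n/2-2$.
\end{proof}

\subsection{Dimension four}\label{4.5}
For $n=4$ the tractor $W$ no longer contains the Weyl tensor, and we put
$\cW:=X_{[A}\Om_{BC]DE}$ instead. This again has weight $1-n/2=-1$. Our
formulae in this dimension have a different shape. They use the curved Casimir
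operator $\mathcal C$ of \cite{CS}, which is a natural operator on every
natural bundle. It preserves natural subbundles and acts on irreducible
subquotients by the scalars $\beta(\delta,\lambda)$.

Fix $w\geq4$. Let $U$ be a symmetric trace--free contraction of
$X^{\ot(d-1)}\ot\dD^{a_1}\cW\ot\dots\ot\dD^{a_d}\cW$ with $d\geq2$ and with
$w-1$ free indices. The bundle of which $U$ is a section is filtered by
degree. Its subquotients of degree $\delta\leq w$ have types
$\ell\leq w-\delta$, and the part of degree $w$ consists of the multiples of
$X^{\ot(w-1)}$. As $U$ is at least quadratic in the curvature, its components
of degree less than four vanish. Hence
$$
\prod_{\delta=4}^{w-1}\ \prod_{\ell=0}^{w-\delta}
\big(\mathcal C-\beta(\delta,\ell)\big)U=X^{\ot(w-1)}I(U)
$$
defines a scalar conformal invariant $I(U)$ of weight $-w$.

\begin{prop*}
In dimension four, the invariants $I(U)$ span all non--constant scalar
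conformal invariants.
\end{prop*}
\begin{proof}
Let $I$ have weight $-w$. As before, its principal degree $d$ is at least two.
The leading term of $X^{\ot(w-1)}I$ is an element of degree one in
$\Inv(\sW^{\ot d}\ot S^{w-1}_0\V)$. The simple modules with the infinitesimal
character of $\sS$ start in degree one or three. So in the corresponding
summand of any module, all vectors of degree one are killed by $\g_1$. Thus
$\Inv$ is exact in degree one, and we can lift the leading term along the
surjection $\sS\ot\V^{\ot5}\to\sW$ defined by $\cW$, in all factors.
Proposition \ref{2.4}(1), whose proof is valid for $n=4$, shows that it is the
leading term of a linear combination of tractors $U$. Repeating this with the
difference, we write $X^{\ot(w-1)}I$ as a linear combination of such tractors.
By \eqref{cas}, the above polynomial in $\mathcal C$ acts on $X^{\ot(w-1)}I$
by a nonzero scalar.
\end{proof}

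\subsection*{Remarks}
Only the linear part of $\cW$ enters the proofs for $n\geq6$. So in Theorems
\ref{3.4} and \ref{4.3} one may replace $\cW$ by
$\tilde\nabla^{(n-6)/2}\tilde R$, the last derivative covered by
\cite[Theorem 3.4(1)]{CG}. The proofs also show that every scalar invariant of
the linearised curvature on the flat model is the leading term of a conformal
invariant of curved structures.

For $n=6$, the invariant $Q_1$ has the same quadratic part as
$2\|\tilde\nabla\tilde R\|^2$. The tractor formula for the latter in
\cite[3.5]{CG} has a factor $n-6$ in its denominator. Theorem \ref{4.4} shows
that no other invariant bilinear tractor operator, applied to $W$, can replace
it in that dimension.

Our spanning sets are not linearly independent, and we do not determine the
relations. For natural tractors with free indices, Theorem \ref{3.4} leaves
out the principal degrees one and two, and we make no claim about these.

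\end{document}
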